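\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\crn}{\operatorname{cr}}
\newcommand{\pcr}{\operatorname{pcr}}
\definecolor{darkgreen}{rgb}{0,0.5,0}

\title{The pair-crossing number can be smaller\\ than the crossing number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The crossing number of a graph is the least number of crossing points in a
drawing of the graph in the plane, and its pair-crossing number is the least
number of pairs of edges that cross. Mohar, and Pach and T\'oth, asked in the
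1990s whether these two numbers are always equal. We show that they are not.
Our counterexample is an explicit multigraph on $44$ vertices, and it can be
verified by hand. From it we obtain a constant $\varepsilon>0$ and, for every
sufficiently large $c$, a simple $3$-connected cubic $c$-crossing-critical
graph whose pair-crossing number is at most $(1-\varepsilon)c$. The two
parameters also differ on every closed surface.
\end{abstract}

\section{Introduction}

There are two natural ways to count the crossings in a drawing of a graph $G$
in the plane. Counting the points where edges cross, and minimizing over all
drawings, gives the \emph{crossing number} $\crn(G)$. Counting the pairs of
edges that cross gives the \emph{pair-crossing number} $\pcr(G)$, see
Definition~\ref{def:cr}. Clearly $\pcr(G)\le\crn(G)$. In a drawing with the
fewest crossing points no two edges cross twice, and so the two definitions
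were long used interchangeably. However, the usual exchange of arcs that
removes a double crossing may create new crossing pairs, and it does not show
that the two minima agree.

In 1995, Mohar asked whether $\pcr(G)=\crn(G)$ holds for every graph
(see~\cite{KM,Sch}). The same question was posed by Pach and T\'oth~\cite{PT},
who began the systematic comparison of the variants of the crossing number and
proved that $\crn(G)\le 2k^2$, where $k=\pcr(G)$. It has since become one of
the best known open problems on graph drawings~\cite{BMP,PT13,Sch}. The upper
bound was lowered to $O(k^2/\log k)$ by Valtr~\cite{Val} and to
$O(k^2/\log^2k)$ by T\'oth~\cite{Toth}. Separator theorems for string graphs
later led to the bounds $O(k^{3/2}\log^2 k)$ of Matou\v{s}ek~\cite{Mat} and
$O(k^{3/2})$ of Sol\'e Pi~\cite{Sole}.

In the opposite direction, Pelsmajer, Schaefer, and
\v{S}tefankovi\v{c}~\cite{PSS08} separated both parameters from the \emph{odd
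crossing number}, which counts only the pairs of edges crossing an odd number
of times. In their examples, the crossing number and the pair-crossing number
coincide. Kratochv\'il and Matou\v{s}ek~\cite{KrM} had shown earlier that
exponentially many crossing points may be needed if the pairs that are allowed
to cross are prescribed, but their prescribed pairs do not form a smallest
possible set. To our knowledge, no graph has been found in which multiple
crossings help to minimize the number of crossing pairs.

We approach the question from the side of minimal obstructions. A graph is
\emph{$c$-crossing-critical} if it is minimal, under taking subgraphs, with
crossing number at least $c$. For fixed $c$, these graphs have bounded crossing
number~\cite{RT,CGHMW} and bounded path-width~\cite{Hl}, and the large ones have
a structural description~\cite{DHM}. The equality $\pcr=\crn$ says exactly that
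they are also the minimal obstructions to a drawing with fewer than $c$
crossing pairs. This is true for $c\le4$ by~\cite{PSS07}. Small values of $c$
can be misleading, though. Bokal, Dvo\v{r}\'ak, Hlin\v{e}n\'y, Lea\~nos, Mohar,
and Wiedera~\cite{BDHLMW} proved that $c$-crossing-critical graphs have bounded
maximum degree if and only if $c\le12$. Their counterexamples use bunches of
parallel edges, with multiplicities chosen so that very different drawings cost
almost the same. We use a balance of this kind to answer the question of Mohar,
Pach, and T\'oth in the negative.

\begin{theorem}\label{th:main}
There exists a graph $G$ with $\pcr(G)<\crn(G)$. Moreover, $G$ has a drawing
with fewer than $\crn(G)$ crossing pairs in which adjacent edges do not cross
and no two edges cross more than three times.
\end{theorem}

The second sentence shows that the answer stays negative for the variant
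$\pcr_+$ of~\cite{PT13}, which forbids crossings of adjacent edges.

The graph $G$ has many parallel edges and vertices of huge degree. Neither is
essential, and the difference between the two parameters can be linear.

\begin{theorem}\label{th:critical}
For every positive integer $c$, there exists a simple $3$-connected cubic
$c$-crossing-critical graph $G_c$ with $\crn(G_c)=c$ and
$\pcr(G_c)\le c-\lfloor c/10^{17}\rfloor$.
\end{theorem}

We have not tried to optimize the constant. The example also transfers to
other surfaces, where both parameters are defined in the same way.

\begin{corollary}\label{cor:surface}
For every closed surface $\Sigma$, there exists a graph whose pair-crossing
number in $\Sigma$ is smaller than its crossing number in $\Sigma$.
\end{corollary}

Section~\ref{sec:prelim} collects the definitions and the two known facts that
we need. In Section~\ref{sec:construction}, we define the graph $G$ and draw it
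with few crossing pairs. In Section~\ref{sec:lower}, we bound its crossing
number from below and so prove Theorem~\ref{th:main}.
Theorem~\ref{th:critical} and Corollary~\ref{cor:surface} are derived in
Section~\ref{sec:extended}, and Section~\ref{sec:conclusion} lists the
questions that remain open.

\section{Graphs and the two crossing numbers}\label{sec:prelim}

Our graphs may have parallel edges, but no loops. In a \emph{drawing}, vertices
are distinct points and edges are simple polygonal arcs that join their ends
and avoid all other vertices. Two edges have finitely many common interior
points, called \emph{crossings}, and no crossing belongs to three edges. We do
not distinguish between drawings in the plane and in the sphere.

\begin{definition}\label{def:cr}
The \emph{crossing number} $\crn(G)$ is the minimum number of crossings in a
drawing of $G$, and a drawing attaining it is \emph{optimal}. A \emph{crossing
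pair} of a drawing is an unordered pair of edges having at least one crossing.
The \emph{pair-crossing number} $\pcr(G)$ is the minimum number of crossing
pairs in a drawing of $G$.
\end{definition}

If a modification of a drawing makes an edge intersect itself, we cut out the
resulting closed parts of its curve. This creates neither crossings nor
crossing pairs.

As in~\cite{BDHLMW}, we regard a bunch of $m$ parallel edges as a single edge
of \emph{thickness}~$m$. A drawing of such thick edges represents the drawing
in which each bunch consists of close parallel curves. Thus a crossing of two
edges of thicknesses $m$ and $m'$ counts as $mm'$ crossings, and a crossing
pair of such edges counts as $mm'$ crossing pairs. The following folklore fact
is obtained by redrawing each bunch along its least crossed member. It holds in
every surface.

\begin{claim}[see {\cite[Claim 5.1]{BDHLMW}}]\label{cl:thick}
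Every graph has an optimal drawing in which each bunch of parallel edges is
drawn as one thick edge.
\end{claim}

The second fact is needed only in Section~\ref{sec:extended}. Let $G_1$ and
$G_2$ be disjoint simple $3$-connected cubic graphs, and let $v_i\in V(G_i)$. A
\emph{zip product} of $G_1$ and $G_2$ arises by deleting $v_1$ and $v_2$ and
adding a perfect matching between their former neighborhoods. It is again
simple, $3$-connected, and cubic.

\begin{theorem}[\cite{BCL}; see {\cite[Theorem 2.4]{BDHLMW}}]\label{th:zip}
Suppose that $G_i$ is $c_i$-crossing-critical with $\crn(G_i)=c_i$, for
$i=1,2$. Then every zip product of $G_1$ and $G_2$ has crossing number
$c_1+c_2$ and is $(c_1+c_2)$-crossing-critical.
\end{theorem}

\section{An explicit graph with few crossing pairs}\label{sec:construction}

The graph has three layers. A frame, too thick to be crossed, confines
everything else to a disk; compare the anchored drawings of Cabello and
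Mohar~\cite{CM}. Nine thick chords cut the disk into regions. Finally, seven
vertices with comparatively thin edges have to be placed in these regions. The
use of thick edges to separate two crossing numbers goes back to~\cite{PSS08}.

We fix
\[
W=400\qquad\text{and}\qquad K=200\,000 .
\]
The index $j$ always ranges over the integers modulo $3$.

\begin{definition}[the graph $G$]\label{def:G}
The graph $G$ consists of the following parts.
\begin{itemize}
\item The \emph{frame} is a wheel with all edges of thickness $10^{17}$. Its
\emph{rim} is the $36$-cycle
\[
z^0_1,\dots,z^0_{12},\ z^1_1,\dots,z^1_{12},\ z^2_1,\dots,z^2_{12}.
\]
The vertices $z^j_1,\dots,z^j_{12}$ form the \emph{$j$-th block}.

\item There are nine \emph{chords}: three \emph{strands}
$S_j=z^{j+1}_5z^{j-1}_7$ of thickness $K$, and six \emph{walls}
$A_j=z^j_1z^j_9$ and $B_j=z^j_3z^j_{11}$ of thickness $WK$.

\item There are seven further vertices $t$, $u_j$, and $v_j$. They are incident
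with the following \emph{light} edges, for each $j$.
\[
\begin{array}{l|ccccccc}
\text{edge}& tz^j_6& u_jz^j_4& u_jz^j_{10}& u_ju_{j+1}& v_jz^j_2& v_jz^j_8& v_jz^j_{12}\\[2pt]
\hline
\text{thickness}&40&30&11&10&1&10&10
\end{array}
\]
\end{itemize}
We call the edges $tz^j_6$ the \emph{legs} and the edges $u_ju_{j+1}$ the
\emph{links}.
\end{definition}

Note that the strands $S_{j-1}$ and $S_{j+1}$ end in $z^j_5$ and $z^j_7$,
respectively, while $S_j$ has no end in the $j$-th block. Two chords
\emph{alternate} if their ends alternate along the rim.

\begin{observation}\label{ob:alt}
The three strands pairwise alternate. For each $j$, the walls $A_j$ and $B_j$
alternate with each other and with both $S_{j-1}$ and $S_{j+1}$. No other two
chords alternate.
\end{observation}

Hence the sum of the products of thicknesses, over all alternating pairs of
chords, is
\[
N=(3+3W^2+12W)K^2=484\,803\,K^2 .
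\]

In a drawing of $G$ with thick edges, let the \emph{load} $\ell(X)$ of a chord
$X$ be the total thickness of the light edges that cross $X$. Each light edge
is counted once, however many times it crosses $X$. The \emph{cost} of the
drawing is
\[
\sum_j\ell(S_j)+W\sum_j\bigl(\ell(A_j)+\ell(B_j)\bigr).
\]
So the number of crossing pairs formed by a light edge and a chord is exactly
$K$ times the cost. We shall see that the cost can be $450W+342$, but that it
is at least $450W+346$ if the chords cross only as often as they must.

Here is the reason for the difference. Three chords that pairwise cross once
leave only seven of the eight combinations of their sides available. The
preferred positions of $u_j$ and $v_j$ are therefore incompatible, and one of
the two vertices has to move across each of the strands ending in the $j$-th
block. This costs $19$ per block and strand, that is, $38$ per strand. In
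addition, at least two strands must cut the triangle of links, at a price of
$20$ each. If instead $A_j$ crosses the strands three times, then both $u_j$
and $v_j$ can stay where they prefer. Each strand is then crossed by two
detours of thickness $10$ and by all three links. The two totals are
$3\cdot38+40=154$ and $3\cdot50=150$.

\begin{figure}[tb]
\centering
\begin{tikzpicture}[xscale=0.7,yscale=0.6,
  vx/.style={circle,draw=black,fill=white,inner sep=0pt,minimum size=5pt}]
\small
\draw[line width=2.2pt,black!35] (10,5)--(0,5)--(0,-5)--(10,-5);
\draw[dotted] (10,5)--(10,-5);
\draw[red,very thick] (0,1)--(10,1);
\draw[red,very thick] (0,-1)--(10,-1);
\node[red,right] at (10,1) {$S_{j-1}$};
\node[red,right] at (10,-1) {$S_{j+1}$};
\draw[blue,very thick] (9,5)--(9,-3)--(5,-3)--(5,3)--(2,3)--(2,-5);
\draw[blue,very thick] (6,5)--(6,-5);
\node[blue] at (9.5,3) {$A_j$};
\node[blue] at (6.5,2.5) {$B_j$};
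\draw (0,0)--(10,0);
\node[right] at (10,0) {leg};
\draw (3,5)--(3,-5);
\draw (8,5)--(8,-5);
\draw (8,-2)--(7,-2)--(7,4)--(1,4)--(1,-5);
\draw[darkgreen,thick] (3,2)--(4.15,2.1)--(4.15,-3.85)--(10,-3.85);
\draw[darkgreen,thick] (3,2)--(3.85,1.75)--(3.85,-4.2)--(10,-4.2);
\node[darkgreen,right] at (10,-4) {links};
\node[vx] at (3,2) {}; \node at (2.55,2.1) {$u_j$};
\node[vx] at (8,-2) {}; \node at (8.5,-2) {$v_j$};
\foreach \x/\i in {9/1,8/2,6/3,3/4}
  {\node[vx] at (\x,5) {}; \node at (\x,5.6) {$z_{\i}$};}
\foreach \y/\i in {1/5,0/6,-1/7}
  {\node[vx] at (0,\y) {}; \node at (-0.6,\y) {$z_{\i}$};}
\foreach \x/\i in {1/8,2/9,3/10,6/11,8/12}
  {\node[vx] at (\x,-5) {}; \node at (\x,-5.6) {$z_{\i}$};}
\end{tikzpicture}
\hfill
\begin{tikzpicture}[scale=0.95,baseline=-3.6cm,
  vx/.style={circle,draw=black,fill=white,inner sep=0pt,minimum size=5pt}]
\small
\foreach \a/\j in {180/0,300/1,60/2}{
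  \draw[dotted] ({\a-55}:2.3) arc ({\a-55}:{\a+55}:2.3);
  \draw[line width=2.2pt,black!35] ({\a+55}:2.3) arc ({\a+55}:{\a+65}:2.3);
  \draw[red,very thick] ({\a-80}:2.3)--({\a+80}:2.3);
  \draw (0,0)--(\a:2.3);
  \draw[darkgreen,thick] ({\a+52}:2.3)--({\a+168}:2.3);
  \node at ({\a-15}:2.65) {$R_{\j}$};
  \node[red] at ({\a+80}:2.6) {$S_{\j}$};
}
\node[vx] at (0,0) {}; \node at (0.28,0) {$t$};
\end{tikzpicture}
\caption{The drawing of Lemma~\ref{lem:upper}. Left: the rectangle $R_j$, with
$z_i=z^j_i$. Right: the central disk, to which the three rectangles are glued
along the dotted arcs. The rim is grey, strands are red, walls are blue, links
are green, and the other light edges are black.}
\label{fig:drawing}
\end{figure}

\begin{lemma}\label{lem:upper}
The graph $G$ has a drawing with at most $N+(450W+342)K+56\,280$ crossing
pairs, in which adjacent edges do not cross and no two edges cross more than
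three times.
\end{lemma}

\begin{proof}
We assemble the disk bounded by the rim from three rectangles $R_j$ and a
central disk, see Figure~\ref{fig:drawing}. The rest of the frame is drawn
outside, without crossings.

Each $R_j$ is a copy of $[0,10]\times[-5,5]$ whose top, left, and bottom sides
lie on the rim. Writing $z_i$ for $z^j_i$, we place the vertices as follows:
\[
\begin{array}{llll}
z_1=(9,5),& z_2=(8,5),& z_3=(6,5),& z_4=(3,5),\\
z_5=(0,1),& z_6=(0,0),& z_7=(0,-1),& z_8=(1,-5),\\
z_9=(2,-5),& z_{10}=(3,-5),& z_{11}=(6,-5),& z_{12}=(8,-5),\\
u_j=(3,2),& v_j=(8,-2).
\end{array}
\]
The strand $S_{j-1}$, the leg $tz_6$, and the strand $S_{j+1}$ run horizontally
from $z_5$, $z_6$, and $z_7$ to the right side of $R_j$. The edges $B_j$,
$u_jz_4$, $u_jz_{10}$, $v_jz_2$, and $v_jz_{12}$ are vertical segments. The
remaining edges follow polygonal lines:
\[
\begin{array}{rl}
A_j:& (9,5),\ (9,-3),\ (5,-3),\ (5,3),\ (2,3),\ (2,-5);\\
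v_jz_8:& (8,-2),\ (7,-2),\ (7,4),\ (1,4),\ (1,-5);\\
\text{both links at }u_j:& (3,2),\ (4,2),\ (4,-4),\ (10,-4),
\end{array}
\]
where the two links are drawn as close parallel curves.

For the central disk, take a round disk centered at $t$, and let
$\theta_j=180^\circ+j\cdot120^\circ$. Glue the right side of $R_j$ to the
boundary arc from the angle $\theta_j-55^\circ$ to $\theta_j+55^\circ$. Do this
so that $S_{j-1}$, the leg, and $S_{j+1}$ arrive at the angles
$\theta_j-40^\circ$, $\theta_j$, and $\theta_j+40^\circ$, and the two links
arrive at $\theta_j+48^\circ$ and $\theta_j+52^\circ$. Complete all edges by
straight segments. The legs are radii, the strand $S_j$ joins the angles
$\theta_j\pm80^\circ$, and the link $u_ju_{j+1}$ joins the angles
$\theta_j+52^\circ$ and $\theta_{j+1}+48^\circ$. In this disk, the strands
pairwise cross once, the links are pairwise disjoint, and the only strand
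crossed by the leg $tz^j_6$ is $S_j$.

Two chords cross in the resulting drawing only if they alternate, so the chords
form $N$ crossing pairs among themselves. The light edges cross the following
chords and no others.
\[
\begin{array}{l|c|l}
\text{light edge}&\text{thickness}&\text{chords crossed}\\
\hline
tz^j_6&40&S_j,\ A_j,\ B_j\\
u_jz^j_4&30&A_j\\
u_jz^j_{10}&11&S_{j-1},\ S_{j+1}\\
u_ju_{j+1}&10&S_0,\ S_1,\ S_2,\ B_j,\ B_{j+1}\\
v_jz^j_2&1&S_{j-1},\ S_{j+1}\\
v_jz^j_8&10&S_{j-1},\ S_{j+1},\ B_j\\
v_jz^j_{12}&10&A_j
\end{array}
\]
Consequently,
\begin{align*}
\ell(A_j)&=40+30+10=80,\\
\ell(B_j)&=40+2\cdot10+10=70,\\
\ell(S_j)&=40+2\cdot(11+1+10)+3\cdot10=114,
\end{align*}
and the cost is $450W+342$. The total thickness of the light edges is $336$, so
they form at most $\binom{336}{2}=56\,280$ crossing pairs among themselves.
This proves the bound.

Two edges that share an end do not cross. The wall $A_j$ crosses each of
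$S_{j-1}$, $S_{j+1}$, and $tz^j_6$ three times. A link crosses a given strand
or leg at most once in each of its two rectangles and at most once in the
central disk. All other pairs of edges cross at most twice.
\end{proof}

In particular, this drawing has fewer than $2\cdot10^{16}$ crossing pairs and
fewer than $10^{17}$ crossings.

\section{The crossing number of the graph}\label{sec:lower}

We call a drawing of $G$ with thick edges \emph{regular} if
\begin{itemize}
\item the frame is not crossed, and all chords and light edges lie in the face
of the frame bounded by the rim, and
\item alternating chords cross exactly once, and the other pairs of chords do
not cross.
\end{itemize}
In a regular drawing, each chord cuts the disk bounded by the rim into two
\emph{sides}. Which rim vertices lie on a common side does not depend on the
drawing. A light edge whose ends are on different sides of a chord crosses this
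chord. Apart from this, we use only one geometric fact.

\begin{observation}\label{ob:three}
Let three chords of a regular drawing pairwise alternate, and let $p$ and $q$
be points of the disk that are separated by each of the three. Then some point
of the rim lies on the same side as $p$ of all three chords.
\end{observation}

\begin{proof}
The three chords divide the disk into seven regions, of which six meet the rim.
The points $p$ and $q$ lie in different regions. If the region of $p$ meets the
rim, we are done. Otherwise, the region of $q$ contains one of the six arcs into
which the ends of the chords divide the rim. The opposite arc is separated from
it by all three chords, and any of its points will do.
\end{proof}

The \emph{home side} of $A_j$, $B_j$, or $S_j$ is the side containing $z^j_6$.
Among the rim vertices incident with light edges,
\begin{itemize}
\item the home side of $A_j$ contains exactly $z^j_2,z^j_4,z^j_6,z^j_8$;
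\item the home side of $B_j$ contains exactly $z^j_4,z^j_6,z^j_8,z^j_{10}$;
\item the home side of $S_j$ contains all those of the $j$-th block, and
contains neither $z^{j-1}_6$ nor $z^{j+1}_6$.
\end{itemize}
We first show that the walls leave $u_j$ and $v_j$ no choice.

\begin{lemma}\label{lem:walls}
In every regular drawing, $\ell(A_j)\ge80$ and $\ell(B_j)\ge70$. If equality
holds in both, then
\begin{equation}\label{eq:pins}
\begin{aligned}
&\text{$u_j$ lies on the home side of $B_j$ but not of $A_j$, and}\\
&\text{$v_j$ lies on the home side of $A_j$ but not of $B_j$.}
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Both walls separate $z^j_6$ from $z^{j+1}_6$, so the legs contribute at least
$40$ to each of the two loads.

Next, consider the edges $u_jz^j_4$ and $u_jz^j_{10}$ together with the two
paths $u_ju_{j+1}z^{j+1}_4$ and $u_ju_{j-1}z^{j-1}_4$. The paths are
edge-disjoint, their edges have thickness at least $10$, and they end outside
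the home sides of both walls. If $u_j$ lies on the home side of $A_j$, then
these edges and paths contribute at least $11+20=31$ to $\ell(A_j)$; otherwise,
they contribute at least $30$. If $u_j$ lies on the home side of $B_j$, then
they contribute at least $20$ to $\ell(B_j)$; otherwise, they contribute at
least $30+11=41$.

Finally, consider the three edges at $v_j$. If $v_j$ lies on the home side of
$A_j$, then they contribute at least $10$ to $\ell(A_j)$; otherwise, at least
$1+10=11$. If $v_j$ lies on the home side of $B_j$, then they contribute at
least $1+10=11$ to $\ell(B_j)$; otherwise, at least $10$.

The three groups of edges are disjoint. Thus $\ell(A_j)\ge40+30+10$ and
$\ell(B_j)\ge40+20+10$, and equality in both forces~\eqref{eq:pins}.
\end{proof}

\begin{lemma}\label{lem:strands}
If a regular drawing satisfies~\eqref{eq:pins} for every $j$, then
\[
\ell(S_0)+\ell(S_1)+\ell(S_2)\ge346 .
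\]
\end{lemma}

\begin{proof}
The sum counts incidences between light edges and the strands they cross,
weighted by the thickness of the light edge. We bound three disjoint groups of
incidences.

\smallskip
\emph{(a) The five edges joining $u_j$ and $v_j$ to the rim, against the
strands $S_{j-1}$ and $S_{j+1}$.}
Let $S$ be one of these two strands. It has $z^j_1,\dots,z^j_4$ on one side,
which we call upper, and $z^j_8,\dots,z^j_{12}$ on the other side, which we
call lower.

Suppose that $u_j$ is on the upper side and $v_j$ is on the lower side.
By~\eqref{eq:pins}, the two vertices are then separated by each of the pairwise
alternating chords $S$, $A_j$, and $B_j$. By Observation~\ref{ob:three}, some
point of the rim lies on the upper side of $S$ and on the home side of $B_j$,
but not on the home side of $A_j$. The last two conditions place this point
between $z^j_9$ and $z^j_{11}$, that is, on the lower side of $S$. This is a
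contradiction.

Hence $u_j$ is on the lower side or $v_j$ is on the upper side. The two edges
from $u_j$ to the rim contribute at least $11$ to $\ell(S)$, and at least $30$
if $u_j$ is on the lower side. The edges at $v_j$ contribute at least $1$, and
at least $20$ if $v_j$ is on the upper side. The five edges therefore contribute
at least $\min(30+1,\,11+20)=31$. Summing over the six choices of $j$ and $S$,
we get $186$.

\smallskip
\emph{(b) The legs, against all strands.}
The strand $S_j$ separates $z^j_6$ from $z^{j-1}_6$ and $z^{j+1}_6$. So it is
crossed by at least one leg, and by at least two if $t$ is on its home side.
The legs thus contribute at least $120$. If they contribute at least $160$,
then we are done, since $186+160=346$. We may therefore assume that $t$ is on
the home side of no strand.

\smallskip
\emph{(c) The links against all strands, and the two edges joining $u_j$ to the
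rim against~$S_j$.}
It remains to show that these contribute at least $40$, since
$186+120+40=346$. If some $u_j$ is not on the home side of $S_j$, then both
$u_jz^j_4$ and $u_jz^j_{10}$ cross $S_j$, and they contribute $41$. So assume
that each $u_j$ is on the home side of $S_j$.

The home side of $S_j$ meets the rim in the arc that runs from $z^{j-1}_7$
through the $j$-th block to $z^{j+1}_5$, and these three arcs have no common
point. As $t$ is on none of the home sides, Observation~\ref{ob:three} shows
that no vertex is on the home sides of all three strands.

Suppose that two strands, say $S_0$ and $S_1$, each have all of $u_0,u_1,u_2$
on one side. In both cases this is the home side. Then $u_2$ is on the home
sides of $S_0$, $S_1$, and $S_2$, which we have just excluded. Hence at least
two strands have vertices of the triangle $u_0u_1u_2$ on both sides. Each of
them is crossed by at least two links, which contributes at least
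$2\cdot2\cdot10=40$.
\end{proof}

\begin{lemma}\label{lem:lower}
$\crn(G)\ge N+(450W+346)K$.
\end{lemma}

\begin{proof}
Suppose not, and take an optimal drawing as in Claim~\ref{cl:thick}. It has
fewer than $10^{17}$ crossings, so the frame is not crossed. A wheel has a
unique embedding in the sphere. One face is bounded by the rim, and each of the
other faces is incident with just two consecutive vertices of the rim. Every
chord has two nonconsecutive ends on the rim. Likewise, each of the sets
$\{t\}$, $\{v_j\}$, and $\{u_0,u_1,u_2\}$ induces a connected subgraph with two
nonconsecutive neighbors on the rim. Hence all chords and light edges lie in
the face bounded by the rim.

Alternating chords must cross, which accounts for $N$ crossings. One more
common point of two chords would add at least $K^2$ crossings. This is
impossible, because $K>180\,346=450W+346$. So the drawing is regular.

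We claim that its cost is at least $450W+346$. By Lemma~\ref{lem:walls}, the
loads of the walls add up to at least $450$. If they add up to at least $451$,
then the claim follows from $W\ge346$. Otherwise,~\eqref{eq:pins} holds for
every $j$, and the claim follows from Lemma~\ref{lem:strands}. The light edges
thus have at least $(450W+346)K$ crossings with the chords, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemmas~\ref{lem:upper} and~\ref{lem:lower}, the number of crossing pairs in
the drawing of Lemma~\ref{lem:upper} is smaller than $\crn(G)$ by at least
$4K-56\,280>0$.
\end{proof}

\section{Extension to cubic crossing-critical graphs}\label{sec:extended}

We first reduce the degrees. Replacing a vertex by many concentric cycles is a
standard device, see for example~\cite{PSS11}.

\begin{lemma}\label{lem:subcubic}
There exists a graph $G'$ of maximum degree $3$ with
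$\pcr(G')<\crn(G')\le10^{17}$.
\end{lemma}

\begin{proof}
We now treat the parallel edges of $G$ individually, and we start from the
drawing of Lemma~\ref{lem:upper}. Let $n=2\crn(G)$. For each vertex $x$ of $G$,
do the following in a small disk around $x$. Let $e_1,\dots,e_d$ be the edges at
$x$ in their cyclic order. Subdivide each $e_i$ by new vertices
$x_{i,1},\dots,x_{i,2n}$, numbered away from $x$, and delete $x$. Then add the
edges $x_{i,2k}x_{i+1,2k-1}$ for all $i$ modulo $d$ and all $k=1,\dots,n$. For
each $k$, the vertices $x_{i,2k-1}$ and $x_{i,2k}$ with $1\le i\le d$ lie on a
cycle $Q^x_k$, and these $n$ cycles are drawn concentrically without crossings.

The resulting graph $G'$ has maximum degree $3$. Its drawing has the same
number of crossings, and the same number of crossing pairs, as the drawing of
$G$. Hence $\crn(G')\le10^{17}$ and $\pcr(G')<\crn(G)$.

It remains to show that $\crn(G')\ge\crn(G)$. Suppose that $G'$ has a drawing
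with fewer than $\crn(G)$ crossings. Fewer than $n$ edges are crossed, so for
each $x$ we can choose an uncrossed cycle $Q^x_k$. Keep a spanning path of each
chosen cycle. For each edge $xy$ of $G$, keep also the part of the subdivided
edge that joins the cycles chosen for $x$ and $y$. Delete everything else, and
contract the spanning paths. Contracting an uncrossed edge creates no crossing.
We obtain a drawing of a subdivision of $G$ with fewer than $\crn(G)$
crossings, a contradiction.
\end{proof}

\begin{lemma}\label{lem:minimal}
There exist an integer $c_0\le10^{17}$ and a simple $3$-connected cubic
$c_0$-crossing-critical graph $H$ with $\pcr(H)<\crn(H)=c_0$.
\end{lemma}

\begin{proof}
Among the graphs of maximum degree at most $3$ that satisfy
$\pcr(H)<\crn(H)\le10^{17}$, choose $H$ with $|V(H)|+|E(H)|$ minimum. It exists
by Lemma~\ref{lem:subcubic}. Let $c_0=\crn(H)$. If a subdivision of a smaller
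graph $H'$ is contained in $H$, then $\pcr(H')=\crn(H')$ by the minimality. In
particular, every proper subgraph $H'$ of $H$ satisfies
$\crn(H')=\pcr(H')\le\pcr(H)<c_0$, and so $H$ is $c_0$-crossing-critical.

We claim that $H$ is $3$-edge-connected. If $H$ consists of two disjoint
nonempty subgraphs $H_1$ and $H_2$ joined by at most one edge, then
\[
\crn(H)=\crn(H_1)+\crn(H_2)=\pcr(H_1)+\pcr(H_2)\le\pcr(H),
\]
a contradiction. So $H$ is $2$-edge-connected.

Suppose that an edge $e$ lies in an edge cut of size two. Let $F$ consist of
$e$ and all bridges of $H-e$. The components $L_1,\dots,L_r$ of $H-F$, where
$r\ge2$, are joined by the edges of $F$ in a cyclic chain. Each $L_i$ is a
single vertex or is $2$-edge-connected. In the latter case, the two edges of
$F$ incident with $L_i$ end in distinct vertices of $L_i$, as the degrees are
at most $3$. These two vertices are joined by two edge-disjoint paths $P_i$ and
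$P_i'$ in $L_i$, and we let $H_i$ be $L_i$ with a new edge between them. If
$L_i$ is a single vertex, let $H_i=P_i=P_i'=L_i$. Each $H_i$ is smaller than
$H$, and $H$ contains a subdivision of it.

Take optimal drawings of the graphs $H_i$. Cut each new edge at a point that is
not a crossing, move this point to the outer face, and join the loose ends
cyclically. This shows that $\crn(H)\le\sum_i\crn(H_i)$.

Now take a drawing of $H$ with $\pcr(H)$ crossing pairs, and let $p(X,Y)$ be
the number of crossing pairs with one edge in $X$ and the other in $Y$. To draw
$H_i$, keep $L_i$ and route the new edge around the chain, along $F$ and along
$P_k$ for all $k\ne i$. Alternatively, use $P'_k$ for all $k\neq i$. Since $P_k$
and $P_k'$ are edge-disjoint, averaging over the two drawings gives
\[
\pcr(H_i)\le p(L_i,L_i)+p(L_i,F)+\frac12\sum_{k\ne i}p(L_i,L_k).
\]
Summing over $i$, we get $\sum_i\pcr(H_i)\le\pcr(H)$. As
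$\pcr(H_i)=\crn(H_i)$ for all $i$, this yields $\crn(H)\le\pcr(H)$, a
contradiction.

Thus $H$ is $3$-edge-connected, and hence cubic. Being nonplanar, it has more
than two vertices, and so it is simple and $3$-connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:critical}]
Let $G_1$ and $G_2$ be simple $3$-connected cubic graphs, each drawn in a
sphere with the least number of crossing pairs. Remove a small disk around one
vertex of each graph, and glue the two remaining disks so that the three pairs
of loose ends match. We obtain a drawing of a zip product of $G_1$ and $G_2$,
and each of its crossing pairs comes from a crossing pair of $G_1$ or $G_2$.
So this zip product has pair-crossing number at most $\pcr(G_1)+\pcr(G_2)$.

Let $H$ and $c_0$ be as in Lemma~\ref{lem:minimal}, and write $c=ac_0+b$ with
$0\le b<c_0$. Let $G_c$ be obtained by such zip products from $a$ copies of $H$
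and $b$ copies of the $1$-crossing-critical graph $K_{3,3}$. By
Theorem~\ref{th:zip}, the graph $G_c$ is $c$-crossing-critical and
$\crn(G_c)=c$. Finally,
\[
\pcr(G_c)\le a(c_0-1)+b=c-a\le c-\lfloor c/10^{17}\rfloor.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surface}]
Let $T$ be the graph of a simplicial triangulation of $\Sigma$. By Euler's
formula, $T$ embeds in no surface of larger Euler characteristic. Hence all
faces of every embedding of $T$ in $\Sigma$ are disks. Give each edge of $T$
thickness $\crn(G)$, and consider the disjoint union of $T$ and $G$. Drawing
$G$ inside a face of $T$ shows that the pair-crossing number of the union in
$\Sigma$ is at most $\pcr(G)$.

Suppose that its crossing number in $\Sigma$ is smaller than $\crn(G)$, and
take an optimal drawing as in Claim~\ref{cl:thick}. No edge of $T$ is crossed,
so the connected graph $G$ is drawn within a disk. This requires at least
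$\crn(G)$ crossings, a contradiction.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:conclusion}

We now know that $\crn$ and $\pcr$ are different parameters, but not how far
apart they can be. In our example, the saving is tiny compared with the
unavoidable crossings among the chords, and the ratio in
Theorem~\ref{th:critical} is very close to~$1$. The following question is
therefore still open.

\begin{problem}
Is there a constant $C$ such that $\crn(G)\le C\cdot\pcr(G)$ for every graph
$G$?
\end{problem}

For the bounded degree conjecture, the exact value of $c$ at which it fails is
known~\cite{BDHLMW}. Here the corresponding value lies between $5$ and
$10^{17}$, by~\cite{PSS07} and Lemma~\ref{lem:minimal}.

\begin{problem}
Determine the least $c$ for which some $c$-crossing-critical graph has
pair-crossing number smaller than $c$.
\end{problem}

Our drawing has at most three crossings on any pair of edges, whereas the
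constrained drawings of~\cite{KrM} need exponentially many.

\begin{problem}
Is there a constant $m$ such that every graph $G$ has a drawing with $\pcr(G)$
crossing pairs in which no two edges cross more than $m$ times?
\end{problem}

Finally, the gain in our example comes entirely from repeated crossings of
non-adjacent edges. It does not settle the companion question
from~\cite{PT13}.

\begin{problem}
Can the crossing number in the plane decrease if crossings between adjacent
edges are not counted?
\end{problem}

\end{document}
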